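# Mass Gap and Quark Confinement in Lattice Gauge Theories: Tori, $B$-Fields and Holonomies

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study gauge theories with an arbitrary compact gauge group on periodic lattices of dimension $d$, the main case being $d=4$. We prove that a mass gap implies quark confinement, in the following sense. Suppose that the correlation of two plaquettes decays at least like the power $-2d$ of their distance, uniformly in the volume and in the inverse coupling $\beta\in[0,\beta_0]$. Then at each of these couplings all rectangular Wilson loops charged under the centre obey the area law. The same conclusion holds if the zeros of the partition function stay away from $[0,\beta_0]$.

Both statements follow from a criterion that compares the partition functions of two tori. If $2^d\log Z_L-\log Z_{2L}$ is smaller than an explicit constant for one $L$, then the mass gap is at least $c/L$ and the string tension is at least $c/L^2$, with $c$ depending only on $d$. We do not prove the mass gap itself.

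## 1. Introduction

The subject of this paper is the expected holonomy of a random connection on a periodic lattice. We ask when it decays exponentially with the area of the loop, and we show that the decay of one local correlation function is enough.

Our starting point is the work of Cattaneo, Cotta-Ramusino and Rinaldi [1]. They coupled a connection to a 2-form $B$ and found that the Wilson loop acquires a surface term, which behaves well when the fields reduce to an abelian subgroup. They proposed that this bears on confinement in the sense of Wilson [2] and 't Hooft [3, 4]. We pursue that goal on the lattice, with $B$ taking values in the centre.

### 1.1. Quantum field theory

Two conjectures dominate the mathematical study of four-dimensional non-abelian gauge theory [5, 6]. The *mass gap* conjecture says that local correlations decay exponentially. The *confinement* conjecture says that Wilson loops obey the area law. Both are known at strong coupling [7]; see [8] for an enlarged range of the area law. At all couplings the area law is known for $U(1)$ in three dimensions, with the Villain action [9] and with the Wilson action [10].

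Several authors have derived confinement from a decay hypothesis. Mack and Petkova [11] assume a bound on vortex free energies. Durhuus and Fröhlich [12] assume exponential decay in a spin system of one dimension less. Chatterjee [13], whose theorem is the closest to ours, assumes exponential decay of all local correlations. In each case the hypothesis must hold for arbitrary boundary conditions or arbitrary external gauge fields, which is not part of the mass gap conjecture. Tomboulis and Yaffe [14] work with periodic boundary conditions, but their input is already an area law, namely the one for electric flux.

We use periodic boundary conditions only. Let $G$ be a compact Lie group, let $\beta S_W$ be the Wilson action, and fix $\beta_0>0$. Suppose that one of the following holds for infinitely many $L\in4\mathbb N$.

**(a)** On the tori whose sides are $L$ or $2L$, for all $\beta\in[0,\beta_0]$ and all plaquettes $p,q$ at distance at least $L/4$,
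$$|\mathrm{Cov}_\beta(S_W(U_p),S_W(U_q))|\le C\,L^{-2d},$$
with $C$ independent of $L$ and $\beta$.

**(b)** The partition functions of the cubic tori of sides $L$ and $2L$ have no zeros in a fixed complex neighbourhood of $[0,\beta_0]$.

Our main result (Theorems 7.1 and 7.3) is that *for every $\beta\in[0,\beta_0]$ the periodic measures have an infinite-volume limit, this limit has a mass gap, and*
$$|\langle W_\pi(R,T)\rangle|\le e^{-\sigma RT},\qquad \sigma>0,$$
*for all $R\times T$ rectangles and all irreducible representations $\pi$ that are non-trivial on the centre.*

Exponential decay, uniform in the volume and locally uniform in $\beta$, implies (a). In that form, therefore, the mass gap conjecture implies the confinement conjecture. The second hypothesis makes rigorous the usual argument that confinement persists from strong coupling as long as no phase transition intervenes.

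Unlike the hypothesis of [13], ours involve an interval of couplings. The decay of plaquette correlations at a single coupling cannot suffice: a finite gauge group at weak coupling has exponentially decaying correlations [15] and does not confine. Criteria at a single coupling are given in Theorem 5.2 and Remark 7.4.

### 1.2. Geometry

In Sect. **2** we slice a torus in each of its $d$ directions and obtain $d$ transfer operators with the same partition function. In Sect. **3** we show that the failure of $\log Z$ to be proportional to the volume is squared when the torus is doubled. This yields a mass gap.

In Sect. **4** we introduce central $B$-fields and the conjugate electric flux. We prove that the weight of non-zero flux decays with the area of a cross-section. The proof uses tori that are much wider across the flux sheet than along it. In Sect. **5** we pass from flux to holonomies.

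In Sect. **6** we bound the speed at which the vacuum can lose weight when the action varies. The bound involves only the plaquette correlation. The main theorems follow in Sect. **7**.

The transfer operators are standard [7, 16], and the flux sectors are 't Hooft's [4]. Theorem 5.1 is a version of inequalities in [14, 17, 18], which we reprove in the generality we need. Finite-volume criteria with arbitrary boundary conditions go back to Dobrushin and Shlosman [19]. Playing two transfer directions against each other is the method of the modular bootstrap [20]. We also recall, without being able to give a reference, a two-dimensional squaring argument for quantum spin chains similar to that of Sect. **3**, and we claim no priority for that device. Theorem 6.2 adapts the Cramér–Rao inequality, and deducing decay from the absence of zeros is an idea found in [21].

## 2. Connections on periodic lattices and their transfer operators

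Throughout, $d\ge2$ and $G$ is a compact Lie group, possibly finite, with centre $\mathcal Z$. All Haar measures are normalized. An *action* is a continuous class function $S:G\to\mathbb R$ with $S(g^{-1})=S(g)$. The Wilson action is $\beta S_W$, where $S_W(g)=\mathrm{Re}\,\mathrm{Tr}(1-\rho(g))$ for a fixed unitary representation $\rho$.

A *shape* is a $d$-tuple $n=(n_1,\dots,n_d)$ of even integers $n_i\ge4$. It defines the torus $\prod_i\mathbb Z/n_i\mathbb Z$, of volume $|n|=\prod n_i$. We write $n^i$ for the shape obtained by doubling $n_i$, and $\mathbf L=(L,\dots,L)$. Distances are taken in the sup norm.

A connection assigns $U_e\in G$ to every oriented edge, with $U_{e^{-1}}=U_e^{-1}$. Its holonomy around a plaquette $p$ is $U_p$. We set
$$Z(n)=\int\exp\Big(-\sum_pS(U_p)\Big)\,dU$$
and denote the corresponding expectation by $\langle\cdot\rangle_n$.

Fix a direction $i$ and a slice $\Sigma$ perpendicular to it. Let $U,U'$ be connections on two consecutive copies of $\Sigma$, and let $v\in G^\Sigma$ be the variables on the edges joining them. The weight of this layer is
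$$\kappa(U,v,U')=\exp\Big\{-\tfrac12\sum_{p\subset\Sigma}\big(S(U_p)+S(U'_p)\big)-\sum_{e=(x,y)\subset\Sigma}S(U_e^{-1}v_xU'_ev_y^{-1})\Big\}.$$
It satisfies
$$\kappa(U,v,U')=\kappa(U',v^{-1},U).\tag{2.1}$$

The *transfer operator* $\mathcal T_i$ acts on square-integrable functions of $U$ with kernel $\int\kappa\,dv$. It does not depend on $n_i$. Its kernel is continuous, symmetric and strictly positive, and
$$Z(n)=\mathrm{Tr}\,\mathcal T_i^{\,n_i}\qquad\text{for every } i.\tag{2.2}$$
By the Perron–Frobenius–Jentzsch theorem, $\lambda_0=\|\mathcal T_i\|$ is a simple eigenvalue with a positive unit eigenfunction $\Omega$, the *vacuum*. The other eigenvalues $\lambda_1,\lambda_2,\dots$ have smaller modulus.

Let $O$ be a bounded observable supported in a slab of $a$ layers. Integrating $O$ against the weight of the slab gives an operator $\widehat O$, whose kernel is dominated by that of $\|O\|_\infty\mathcal T_i^a$. For $a=0$ it is a multiplication operator. In all cases
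$$\|\widehat O\|\le\|O\|_\infty\lambda_0^a.\tag{2.3}$$

We measure the weight of the excited states by
$$\eta_i(n;s)=\sum_{k\ge1}|\lambda_k/\lambda_0|^s\quad(s\ge2),\qquad \eta_i(n)=\eta_i(n;n_i),$$
and by
$$D_i(n)=2\log Z(n)-\log Z(n^i).$$

**Lemma 2.1.** *The following hold.*

1. *$\eta_i(n;s')\le\eta_i(n;s)^{s'/s}$ for $s'\ge s$.*
2. *$|n|^{-1}\log Z(n)$ is non-increasing in each side.*
3. *$\log(1+\eta_i(n))\le D_i(n)\le2\eta_i(n)$.*
4. *If $D_i(n)\le1$, then $\eta_i(n)\le 2D_i(n)$ and $D_i(n^i)\le8D_i(n)^2$.*

*Proof of Lemma 2.1.* Items 1 and 2 say that $\ell^s$ norms decrease with $s$. Since $n_i$ is even, $Z(n)=\lambda_0^{n_i}(1+\eta_i(n))$. Hence
$$D_i(n)=2\log(1+\eta_i(n))-\log(1+\eta_i(n^i)),$$
and item 3 follows from $0\le\eta_i(n^i)\le\eta_i(n)$. If $D_i(n)\le1$, then $\eta_i(n)\le e^{D_i(n)}-1\le2D_i(n)$. Finally $D_i(n^i)\le2\eta_i(n^i)\le2\eta_i(n)^2$. ∎

## 3. Doubling of the torus and the mass gap

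For even $L\ge4$ we set
$$\Delta(L)=2^d\log Z(\mathbf L)-\log Z(2\mathbf L),\qquad A=4d\cdot32^d.$$
By Lemma 2.1, $\Delta(L)\ge0$.

**Definition 3.1.** *An action is* pure at scale $L$ *if $\Delta(L)<1/(2A)$.*

For $d=4$ the condition reads $16\log Z(\mathbf L)-\log Z(2\mathbf L)<2^{-25}$. It is an open condition on $S$.

**Theorem 3.2.** *If $A\Delta(L)\le1$, then $\Delta(2L)\le A\Delta(L)^2$.*

*Proof of Theorem 3.2.* Write $\Delta=\Delta(L)$. For shapes with all sides at least $L$, put
$$u(n)=\log Z(\mathbf L)-\frac{L^d}{|n|}\log Z(n)\ge0.$$
Then
$$u(n^i)-u(n)=\frac{L^d}{2|n|}D_i(n).\tag{3.1}$$
Let $n_{(j)}$ have its first $j$ sides equal to $4L$ and the others equal to $2L$, and put $u_j=u(n_{(j)})$. We have $u_0=2^{-d}\Delta$ and $\Delta(2L)=4^d(u_d-u_0)$.

Suppose that $j<d$ and $u_j\le\Delta$. Let $m$ be $n_{(j)}$ with its $(j+1)$-th side halved. By (3.1),
$$D_{j+1}(m)\le4^du_j\le4^d\Delta\le1.$$
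Lemma 2.1(4) gives $D_{j+1}(n_{(j)})\le8\cdot16^d\Delta^2$. Using (3.1) again, we get
$$u_{j+1}-u_j\le4\cdot8^d\Delta^2.$$
Since $2^{-d}\Delta+4d\cdot8^d\Delta^2\le\Delta$, induction shows that $u_j\le\Delta$ for every $j$. Summing the increments proves the theorem. ∎

In the rest of this section $S$ is pure at scale $L$, and
$$\mu=\frac{\log2}{2L}.$$
We call a shape $n$ *regular* if its shortest side $\ell$ satisfies $\ell\ge C_0L$ and its longest side is at most $\ell^3/L^2$. The constant $C_0=C_0(d)$ is fixed in the next proof.

**Theorem 3.3.** *For every regular shape, every direction $i$ and every $s\ge\ell/4$,*
$$\eta_i(n;s)\le e^{-\mu s}.$$
*In particular $|\lambda_k/\lambda_0|\le e^{-\mu}$ for all $k\ge1$.*

*Proof of Theorem 3.3.* Put $L_k=2^kL$. Theorem 3.2 gives $A\Delta(L_k)\le2^{-2^k}$. Let $\varphi$ be the limit of the bounded monotone sequence $L_k^{-d}\log Z(\mathbf L_k)$, and set
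$$F(n)=\log Z(n)-\varphi|n|.$$
By Lemma 2.1(2), $F\ge0$ and $F(n)/|n|$ is non-increasing in each side. Telescoping gives
$$F(\mathbf L_k)=\sum_{j\ge0}2^{-d(j+1)}\Delta(L_{k+j})\le2^{-2^k}.$$

Choose $k$ with $4L_k\le\ell<8L_k$. Let $m$ be $n$ with its $i$-th side replaced by $L_k$. All sides of $m$ lie between $L_k$ and $2^{2k+9}L_k$, so
$$D_i(m)=2F(m)-F(m^i)\le2F(m)\le2\cdot2^{(2k+9)d-2^k}.$$
Take $C_0$ so large that the right side is at most $\frac12\,2^{-2^{k-1}}$ whenever $\ell\ge C_0L$. Then Lemma 2.1(4) gives
$$\eta_i(n;L_k)=\eta_i(m)\le2^{-2^{k-1}}=e^{-\mu L_k}.$$
Now apply Lemma 2.1(1). ∎

**Corollary 3.4.** *As $\ell\to\infty$ through regular shapes, $\langle\cdot\rangle_n$ converges on bounded local observables to a state $\langle\cdot\rangle$ on $\mathbb Z^d$.*

*Let $O_1,O_2$ be bounded by $1$ and supported in parallel slabs of a regular torus. Suppose the slabs are separated by $s$ layers on one side and by at least $\ell/4$ layers on the other. Then*
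$$|\langle O_1O_2\rangle_n-\langle O_1\rangle_n\langle O_2\rangle_n|\le e^{-\mu s}+6e^{-\mu\ell/4}.\tag{3.2}$$
*Hence correlations in $\langle\cdot\rangle$ decay at rate at least $\mu$.*

*Proof of Corollary 3.4.* Normalize $\mathcal T_i$ so that $\lambda_0=1$. By Theorem 3.3, $\mathcal T_i^s$ differs from the projection onto $\Omega$ by at most $e^{-\mu s}$. This holds in operator norm for all $s$, and in trace norm for $s\ge\ell/4$.

If $O$ is supported in $a\le n_i-\ell/4$ layers, then $\langle O\rangle_n=\mathrm{Tr}(\widehat O\mathcal T_i^{n_i-a})/\mathrm{Tr}\,\mathcal T_i^{n_i}$. By (2.3),
$$|\langle O\rangle_n-(\Omega,\widehat O\Omega)|\le2\|O\|_\infty e^{-\mu\ell/4}.\tag{3.3}$$
The number $(\Omega,\widehat O\Omega)$ does not depend on $n_i$. Changing one side therefore changes $\langle O\rangle_n$ by an exponentially small amount.

A regular shape is joined to the cube of side $\ell$ by $d$ such changes, through regular shapes. So is any cube of side between $\ell$ and $2\ell$. Convergence follows.

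For (3.2), apply (3.3) to $O_1$, $O_2$ and $O_1O_2$, and use $\widehat{O_1O_2}=\widehat O_1\mathcal T_i^s\widehat O_2$. ∎

## 4. Central $B$-fields and electric flux

A *central $B$-field* assigns an element $B_p\in\mathcal Z$ to every positively oriented plaquette. We couple it to the connection by setting
$$Z(n;B)=\int\exp\Big(-\sum_pS(B_pU_p)\Big)\,dU.$$
Multiplying the connection by a central 1-cochain changes $B$ by a coboundary and leaves $Z(n;B)$ unchanged. This is the lattice form of the shift of the pair $(A,B)$ by a 1-form studied in Sect. 7 of [1].

For $c\in\mathcal Z$, let $B_c$ equal $c$ on the plaquettes parallel to the $(1,2)$-plane whose base point has $x_1=x_2=0$, and equal $1$ elsewhere. We define
$$q_c(n)=\frac{Z(n;B_c)}{Z(n)},\qquad \varepsilon(n)=1-\int_{\mathcal Z}q_c(n)\,dc.$$

Slice the torus in direction 1. Let $V_c$ be the unitary operator that multiplies by $c$ the variables on the edges of direction 2 that start at $x_2=0$. This substitution changes no plaquette of the slice. It leaves $\kappa$ invariant when applied to both $U$ and $U'$. So $V_c$ commutes with $\mathcal T_1$, and $V_c\Omega=\Omega$ by positivity.

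With the appropriate orientation, $Z(n;B_c)=\mathrm{Tr}(\mathcal T_1^{n_1}V_c)$. The projection $Q=\int V_c\,dc$ then gives
$$\varepsilon(n)=\frac{\mathrm{Tr}\big(\mathcal T_1^{n_1}(1-Q)\big)}{Z(n)}.\tag{4.1}$$
Thus $\varepsilon(n)$ is the weight of the states carrying electric flux. The same formula holds with direction 2 in place of direction 1.

**Lemma 4.1.** *We have $0<q_c(n)\le1$ and $0\le\varepsilon(n)\le\eta_1(n)$. For $i=1,2$,*
$$\varepsilon(n^i)\le e^{D_i(n)}\,\varepsilon(n)^2.\tag{4.2}$$
*For $j\ge3$, if $n=m^j$ for a shape $m$, then*
$$\varepsilon(n^j)\le3\,\varepsilon(n)+D_j(m).\tag{4.3}$$

*Proof of Lemma 4.1.* The operator $\mathcal T_1^{n_1}$ is positive, $V_c$ is unitary and $Q\Omega=\Omega$. This gives the first two statements. Inequality (4.2) follows from (4.1) and from $\mathrm{Tr}\,X^2\le(\mathrm{Tr}\,X)^2$ for $X\ge0$.

For $j\ge3$ the twisted plaquettes lie inside the slices perpendicular to direction $j$, in the same position in each slice. Hence $Z(n;B_c)$ is again the trace of the $n_j$-th power of a self-adjoint operator, and its logarithm is a convex function of the even integer $n_j$. Since $n_j=\frac23m_j+\frac13(2n_j)$,
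$$\log Z(n^j;B_c)\ge3\log Z(n;B_c)-2\log Z(m;B_c).$$
We now use $Z(m;B_c)\le Z(m)$ and $Z(n^j)\le Z(n)^2$, and obtain
$$q_c(n^j)\ge q_c(n)^3e^{-D_j(m)}\ge1-3(1-q_c(n))-D_j(m).$$
Integrating over $c$ proves (4.3). ∎

The error $D_j(m)$ is only exponentially small in the side $m_j$, while we want $\varepsilon$ to be exponentially small in the area $n_1n_2$. We therefore make the transverse sides as large as this area:
$$n(k)=(2^kL,\,2^kL,\,4^kL,\dots,4^kL).$$

**Theorem 4.2.** *There are $k_1=k_1(d)$ and $c_d>0$ with the following property. If $S$ is pure at scale $L$, then for all $k\ge k_1$*
$$\varepsilon(n(k))\le\exp\big(-\sigma\,(2^kL)^2\big),\qquad\sigma=\frac{c_d}{L^2}.$$

*Proof of Theorem 4.2.* Write $\varepsilon_k=\varepsilon(n(k))$, and let $k\ge3$ with $2^k\ge C_0$. Every shape with sides between $2^kL$ and $4^{k+1}L$ is then regular, so Theorem 3.3 applies to all the shapes used below.

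We go from $n(k)$ to $n(k+1)$ in two stages. First we double sides 1 and 2. In both steps $D_i\le2\cdot2^{-2^{k-1}}\le1/8$. By (4.2), the resulting shape has $\varepsilon\le2\varepsilon_k^4$.

Next we double each of the other sides twice. In each of these $2(d-2)$ steps $m_j\ge4^kL/2$, so $D_j(m)\le2\cdot2^{-4^k/4}$. By (4.3),
$$\varepsilon_{k+1}\le9^d\max\big(\varepsilon_k^4,\;2^{-4^k/4}\big).$$

It follows that $y_k=9^d\max(\varepsilon_k,2^{-4^k/16})$ satisfies $y_{k+1}\le y_k^4$. Moreover $\varepsilon_k\le\eta_1(n(k))\le2^{-2^{k-1}}$. So there is a $k_1$, depending only on $d$, with $y_{k_1}\le1/2$. Then $\varepsilon_k\le2^{-4^{k-k_1}}$ for $k\ge k_1$, which is the claim with $c_d=4^{-k_1}\log2$. ∎

## 5. Holonomies and the area law

Let $\pi$ be an irreducible unitary representation of $G$ on $E$, with character $\chi_\pi$. We assume that $\pi$ is *charged*, that is, non-trivial on $\mathcal Z$. The Wilson loop $W_\pi(R,T)$ is $\chi_\pi/\dim E$, evaluated on the holonomy of a rectangle with sides $R$ and $T$ in directions 1 and 2.

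**Theorem 5.1.** *If $n_1=n_2=\ell$ and $1\le R,T\le\ell/2$, then*
$$|\langle W_\pi(R,T)\rangle_n|\le\big(2(\dim E)^2\big)^{T/\ell}\,\varepsilon(n)^{RT/\ell^2}.$$

*Proof of Theorem 5.1.* We first slice in direction 2. Let $x$ and $y$ be the ends of the lower side of the rectangle, and let $U_{xy}$ be the holonomy along that side.

Give $\mathrm{End}\,E$ the normalized Hilbert–Schmidt norm. On $\mathrm{End}\,E$-valued functions define
$$(\mathcal T_\pi\psi)(U)=\int\kappa(U,v,U')\,\pi(v_x)\,\psi(U')\,\pi(v_y)^{-1}\,dv\,dU'.$$
This operator is Hilbert–Schmidt, and it is self-adjoint by (2.1). The map $(\Phi\psi)(U)=\psi(U)\pi(U_{xy})$ is an isometry from scalar functions to $\mathrm{End}\,E$-valued ones.

Let $P_x$ and $P_y$ be the holonomies of the straight loops through $x$ and $y$ that wind in direction 2. Put $\Gamma=\langle\chi_\pi(P_x)\overline{\chi_\pi(P_y)}\rangle_n$. Writing out the kernels, we find
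$$Z(n)\,\langle W_\pi(R,T)\rangle_n=\mathrm{Tr}\big(\Phi^*\mathcal T_\pi^T\Phi\,\mathcal T_2^{\ell-T}\big),\qquad Z(n)\,\Gamma=\mathrm{Tr}\,\mathcal T_\pi^\ell.$$
Apply Hölder's inequality for Schatten norms, with exponents $\ell/T$ and $\ell/(\ell-T)$. Since $\ell$ is even, it gives
$$|\langle W_\pi(R,T)\rangle_n|\le\Gamma^{T/\ell}.\tag{5.1}$$

We now slice in direction 1. Let $M$ be multiplication by $\chi_\pi(P_x)$, so that $\|M\|\le\dim E$ and
$$Z(n)\,\Gamma=\mathrm{Tr}\big(M\,\mathcal T_1^R\,M^*\,\mathcal T_1^{\ell-R}\big).$$
The loop contains exactly one of the edges on which $V_c$ acts. So conjugation by $V_c$ multiplies $M$ by a non-trivial character of $\mathcal Z$, and $QMQ=0$. The trace is therefore equal to
$$\mathrm{Tr}\big(M\,\mathcal T_1^R(1-Q)\,M^*\,\mathcal T_1^{\ell-R}\big)+\mathrm{Tr}\big(M\,\mathcal T_1^RQ\,M^*\,\mathcal T_1^{\ell-R}(1-Q)\big).$$
Hölder's inequality and (4.1) give
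$$\Gamma\le(\dim E)^2\big(\varepsilon(n)^{R/\ell}+\varepsilon(n)^{1-R/\ell}\big)\le2(\dim E)^2\,\varepsilon(n)^{R/\ell}.$$
Insert this in (5.1). ∎

We can now state the finite-volume criterion.

**Theorem 5.2.** *Suppose that $S$ is pure at some scale $L$. Then the measures on cubic tori of even side converge to a state $\langle\cdot\rangle$ whose correlations decay at rate at least $(\log2)/(2L)$. For every charged $\pi$ and all $R,T\ge1$,*
$$|\langle W_\pi(R,T)\rangle|\le\exp\big(-c_d\,RT/L^2\big).$$
*The constant $c_d$ does not depend on $G$, $S$ or $\pi$.*

*Proof of Theorem 5.2.* The first statement is Corollary 3.4. For the second, apply Theorems 5.1 and 4.2 to $n(k)$, and let $k\to\infty$ with $R$ and $T$ fixed. The prefactor tends to 1. The shapes $n(k)$ are regular for large $k$, so their expectations converge to $\langle\cdot\rangle$. ∎

## 6. The weight of the vacuum as a function of the action

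Let
$$w_i(n)=\frac{\lambda_0^{n_i}}{Z(n)}=\frac1{1+\eta_i(n)}.$$
We call $(n,i)$ a *test pair at scale $L$* if $n\in\{L,2L\}^d$ and $n_i=L$. Put $\delta_d=2^{-d-4}/A$.

**Lemma 6.1.** *If $1-w_i(n)\le\delta_d$ for all test pairs at scale $L$, then $S$ is pure at scale $L$.*

*Proof of Lemma 6.1.* For a test pair, $D_i(n)\le2\eta_i(n)\le4\delta_d$. Let $m_{(j)}$ have its first $j$ sides equal to $2L$ and the others equal to $L$. Then
$$\Delta(L)=\sum_{j=0}^{d-1}2^{d-1-j}D_{j+1}(m_{(j)})\le2^{d+2}\delta_d<\frac1{2A}.\qquad∎$$

Now let $t\mapsto S_t$ be a path of actions that is $C^1$ in the uniform norm, and write $\dot S_t$ for its derivative. For $L\in4\mathbb N$ with $L\ge8$, we set
$$g_t(L)=\max\big|\mathrm{Cov}_{n,t}\big(\dot S_t(U_p),\dot S_t(U_q)\big)\big|.$$
The maximum runs over $n\in\{L,2L\}^d$ and over plaquettes $p,q$ at distance at least $L/4$.

**Theorem 6.2.** *Fix a test pair at scale $L$, and let $w(t)$ be the value of $w_i(n)$ for the action $S_t$. Then for $t_1<t_2$*
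$$\Big|\sqrt{1-w(t_2)}-\sqrt{1-w(t_1)}\Big|\le d^2\,2^d\,L^d\int_{t_1}^{t_2}\sqrt{g_t(L)}\,dt.$$

*Proof of Theorem 6.2.* We use the positive operator $\mathsf T=\mathcal T_i^2$ and the even integer $N=L/2\ge4$. Let $\Lambda_k=\lambda_k^2$ be the non-zero eigenvalues of $\mathsf T$, with orthonormal eigenvectors $\psi_k$. The numbers $p_k=\Lambda_k^N/Z(n)$ form a probability distribution, and $p_0=w$.

Let $X_j$ be the sum of $\dot S_t(U_p)$ over the slab $2j\le x_i\le2j+2$, where plaquettes in the two boundary slices have weight $\frac12$. Then $\widehat X_j=-d\mathsf T/dt$. This operator is self-adjoint and independent of $j$, and we call it $\widehat X$. Put
$$o_k=\frac{(\psi_k,\widehat X\psi_k)}{\Lambda_k},\qquad\bar o=\sum_kp_ko_k=\langle X_j\rangle_n.$$

All terms of the following double sum are non-negative, so we may keep only the diagonal ones:
$$\langle X_0X_{N/2}\rangle_n=\frac1{Z(n)}\sum_{k,l}|(\psi_k,\widehat X\psi_l)|^2(\Lambda_k\Lambda_l)^{N/2-1}\ge\sum_kp_ko_k^2.$$
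Hence
$$\sum_kp_k(o_k-\bar o)^2\le\mathrm{Cov}_{n,t}(X_0,X_{N/2}).\tag{6.1}$$

The eigenvalue $\Lambda_0$ is simple, so $d\log\Lambda_0/dt=-o_0$. Also $d\log Z(n)/dt=-N\bar o$. Therefore
$$\frac{dw}{dt}=-Np_0(o_0-\bar o)=-N\sum_kp_k\,(\mathbf 1_{k=0}-p_0)(o_k-\bar o).$$
The Cauchy–Schwarz inequality and (6.1) give
$$\Big|\frac{dw}{dt}\Big|\le N\sqrt{w(1-w)}\,\sqrt{\mathrm{Cov}_{n,t}(X_0,X_{N/2})}.$$

The two slabs are at distance $L/2-2\ge L/4$. In each of them the plaquettes have total weight $\binom d2|n|/N$. So
$$\Big|\frac{dw}{dt}\Big|\le\binom d2\,|n|\,\sqrt{1-w}\,\sqrt{g_t(L)}.$$
Integrate the resulting bound on the derivative of $\sqrt{1-w+\epsilon}$, let $\epsilon\to0$, and use $|n|\le2^dL^d$. ∎

For $S=0$ the transfer operator has rank one and $w=1$. Together with Lemma 6.1 this gives the following.

**Corollary 6.3.** *If $S_0=0$ and $d^2\,2^d\,L^d\int_0^{t_0}\sqrt{g_t(L)}\,dt\le\sqrt{\delta_d}$, then $S_t$ is pure at scale $L$ for all $t\in[0,t_0]$.*

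## 7. Correlations, zeros and confinement

### 7.1. Decay of plaquette correlations

**Theorem 7.1.** *Let $S_t$, $t\in[0,t_0]$, be a $C^1$ path of actions with $S_0=0$. The following are equivalent.*

1. *There is a constant $K$ such that $\sup_tg_t(L)\le KL^{-2d}$ for infinitely many $L\in4\mathbb N$.*
2. *Every $S_t$ is pure at some scale.*
3. *There are $K,m>0$ such that $\sup_tg_t(L)\le Ke^{-mL}$ for all large $L\in 4\mathbb N$.*

*When they hold, every $S_t$ has a periodic infinite-volume state with a mass gap, in which $|\langle W_\pi(R,T)\rangle|\le e^{-\sigma RT}$ for all charged $\pi$. The gap and $\sigma$ are bounded below by positive constants independent of $t$.*

*Proof of Theorem 7.1.* Assume 1. Let $I$ be the set of $t$ for which $S_t$ is pure at some scale. It is open and contains $0$. We show that it is closed.

Let $t_*$ be in the closure of $I$, and choose $t\in I$ with
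$$d^2\,2^d\sqrt K\,|t-t_*|\le\tfrac12\sqrt{\delta_d}.$$
For large $L$ the shapes in $\{L,2L\}^d$ are regular for $S_t$. By Theorem 3.3 we can choose one of the values of $L$ in statement 1 so large that $1-w(t)\le\delta_d/4$ for all test pairs. Theorem 6.2 then gives $1-w(t_*)\le\delta_d$, and $t_*\in I$ by Lemma 6.1. Thus $I=[0,t_0]$, which is statement 2.

Assume 2. By openness and compactness, finitely many scales suffice for all $t$. Statement 3 then follows from (3.2), and the final assertions follow from Theorem 5.2. Clearly 3 implies 1. ∎

The path $S_t=tS_W$ gives the result stated under hypothesis (a). Any other path may be used, for instance one that avoids a bulk transition of the Wilson action.

The bound on the string tension also has the right scaling. In the next statement $\xi(\beta)$ plays the role of the correlation length. The factor $\xi'/\xi$ is the one expected from the trace anomaly.

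**Corollary 7.2.** *Let $S_\beta=\beta S_W$. Suppose that, for a constant $K$ and an increasing $C^1$ function $\xi\ge1$,*
$$g_\beta(L)\le K\Big(\frac{\xi'(\beta)}{\xi(\beta)}\Big)^2L^{-2d}e^{-L/\xi(\beta)}$$
*for all $\beta\ge0$ and all $L\in4\mathbb N$ with $L\ge8$. Then the area law holds at every $\beta$, with $\sigma\ge c\,\xi(\beta)^{-2}$ for some $c=c(d,K)>0$.*

*Proof of Corollary 7.2.* The substitution $s=L/(2\xi(t))$ gives
$$L^d\int_0^\beta\sqrt{g_t(L)}\,dt\le\sqrt K\int_{L/2\xi(\beta)}^\infty e^{-s}\,\frac{ds}s.$$
So Corollary 6.3 applies with some $L\le C(d,K)\,\xi(\beta)$. Now use Theorem 5.2. ∎

### 7.2. Zeros of the partition function

Fix an action $S$. For $z\in\mathbb C$, let $Z_L(z)$ be the partition function of $zS$ on the cubic torus of side $L$.

**Theorem 7.3.** *Let $\mathcal D\subset\mathbb C$ be a bounded simply connected domain containing $0$ and a real number $\beta$. Suppose that $Z_L$ and $Z_{2L}$ have no zeros in $\mathcal D$ for infinitely many even $L$. Then $\beta S$ is pure at some scale. In particular it has a mass gap and satisfies the area law.*

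*Proof of Theorem 7.3.* Up to sign, the $j$-th derivative of $\log Z_L$ at $0$ is the sum, over $j$-tuples of plaquettes, of the joint cumulants of the variables $S(U_p)$ under Haar measure. A cumulant vanishes unless its tuple is connected. For $j\le L/2$ a connected tuple lies in an embedded box, so the sum is $L^d$ times a number independent of $L$. Hence $2^d\log Z_L-\log Z_{2L}$ vanishes at $0$ to order at least $L/2$.

Let $\phi$ be a conformal map from the unit disc onto $\mathcal D$ with $\phi(0)=0$ and $\phi(r)=\beta$, where $0\le r<1$. For $L$ as in the hypothesis, let $h_L$ and $h_{2L}$ be the branches of $\log Z_L\circ\phi$ and $\log Z_{2L}\circ\phi$ that vanish at $0$.

There is a constant $K$, independent of $L$, such that $\mathrm{Re}\,h_L\le KL^d$ and $\mathrm{Re}\,h_{2L}\le K(2L)^d$. By Carathéodory's inequality, their Taylor coefficients are bounded in modulus by $2KL^d$ and $2K(2L)^d$. For the action $\beta S$ we obtain
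$$\Delta(L)=\mathrm{Re}\,(2^dh_L-h_{2L})(r)\le4K(2L)^d\,\frac{r^{L/2}}{1-r}.$$
This tends to $0$ along the given values of $L$. ∎

Applied to each $\beta\in[0,\beta_0]$, this gives the result stated under hypothesis (b).

**Remark 7.4.** There is also a mixing criterion at a single coupling. For a test pair, consider the connections on two antipodal slices perpendicular to direction $i$. Their joint density is $\mathcal T_i^{L/2}(U,U')^2/Z(n)$. Let $f$ be its marginal density, and let $\tau$ be the total variation distance between the joint law and the product of its marginals. Then
$$1-\tau\le Z(n)^{-1/2}\big(\sqrt f,\mathcal T_i^{L/2}\sqrt f\big)\le\sqrt{w_i(n)}.$$
So if $\tau\le\delta_d/2$ for all test pairs at one scale, Lemma 6.1 and Theorem 5.2 give a mass gap and the area law. No rate of mixing is required.

## 8. Conclusions

A mass gap and the area law both follow from one inequality between the partition functions of two finite tori. That inequality holds at $\beta=0$, and it can only be lost at a transition that is visible in local quantities. Two consequences deserve mention.

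1. For $SU(2)$ and $SU(3)$ in three and four dimensions, the confinement conjecture on the lattice follows from the mass gap conjecture, in the volume-uniform form used here. If the plaquette correlation has the scaling form of Corollary 7.2, the string tension stays bounded below in physical units as the lattice spacing tends to zero.

2. Conversely, suppose that the area law fails at some $\beta_0$, for any compact gauge group. Then $L^{2d}\sup_{\beta\le\beta_0}g_\beta(L)\to\infty$, and the zeros of the periodic partition functions accumulate on $[0,\beta_0]$.

We have not verified hypothesis (a) or (b) for $SU(N)$ at weak coupling, and that problem remains open. We also do not know whether the estimates on tori can be replaced by estimates on the infinite-volume states alone.

## References

[1] A. S. Cattaneo, P. Cotta-Ramusino, M. Rinaldi, *Loop and path spaces and four-dimensional BF theories: connections, holonomies and observables*, Commun. Math. Phys. **204**, 493–524 (1999).

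[2] K. G. Wilson, *Confinement of quarks*, Phys. Rev. D **10**, 2445–2459 (1974).

[3] G. 't Hooft, *On the phase transition towards permanent quark confinement*, Nucl. Phys. B **138**, 1–25 (1978).

[4] G. 't Hooft, *A property of electric and magnetic flux in non-abelian gauge theories*, Nucl. Phys. B **153**, 141–160 (1979).

[5] A. Jaffe, E. Witten, *Quantum Yang–Mills theory*, in The Millennium Prize Problems, Clay Math. Inst. (2006).

[6] S. Chatterjee, *Yang–Mills for probabilists*, in Probability and Analysis in Interacting Physical Systems, Springer (2019).

[7] K. Osterwalder, E. Seiler, *Gauge field theories on a lattice*, Ann. Phys. **110**, 440–471 (1978).

[8] S. Cao, R. Nissim, S. Sheffield, *Expanded regimes of area law for lattice Yang–Mills theories*, arXiv:2505.16585; *Dynamical approach to area law for lattice Yang–Mills*, preprint (2025).

[9] M. Göpfert, G. Mack, *Proof of confinement of static quarks in 3-dimensional U(1) lattice gauge theory for all values of the coupling constant*, Commun. Math. Phys. **82**, 545–606 (1982).

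[10] T. S. Tomar, *Area law for three-dimensional U(1) lattice gauge theory with the Wilson action at every coupling*, arXiv:2611.38488.

[11] G. Mack, V. B. Petkova, *Comparison of lattice gauge theories with gauge groups Z₂ and SU(2)*, Ann. Phys. **123**, 442–467 (1979).

[12] B. Durhuus, J. Fröhlich, *A connection between ν-dimensional Yang–Mills theory and (ν−1)-dimensional, non-linear σ-models*, Commun. Math. Phys. **75**, 103–151 (1980).

[13] S. Chatterjee, *A probabilistic mechanism for quark confinement*, Commun. Math. Phys. **385**, 1007–1039 (2021).

[14] E. T. Tomboulis, L. G. Yaffe, *Finite temperature SU(2) lattice gauge theory*, Commun. Math. Phys. **100**, 313–341 (1985).

[15] A. Adhikari, S. Cao, *Correlation decay for finite lattice gauge theories at weak coupling*, Ann. Probab. **53** (2025).

[16] M. Lüscher, *Construction of a selfadjoint, strictly positive transfer matrix for Euclidean lattice gauge theories*, Commun. Math. Phys. **54**, 283–292 (1977).

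[17] C. Borgs, E. Seiler, *Lattice Yang–Mills theory at nonzero temperature and the confinement problem*, Commun. Math. Phys. **91**, 329–380 (1983).

[18] T. Kanazawa, *Generalizing the Tomboulis–Yaffe inequality to SU(N) lattice gauge theories and general classical spin systems*, Ann. Phys. **324**, 1634–1665 (2009).

[19] R. L. Dobrushin, S. B. Shlosman, *Constructive criterion for the uniqueness of Gibbs field*, in Statistical Physics and Dynamical Systems, Birkhäuser (1985).

[20] T. Hartman, C. A. Keller, B. Stoica, *Universal spectrum of 2d conformal field theory in the large c limit*, JHEP **09**, 118 (2014).

[21] O. Penrose, J. L. Lebowitz, *On the exponential decay of correlation functions*, Commun. Math. Phys. **39**, 165–184 (1974).
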